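# An additive basis with a sublogarithmic representation function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a set $A$ of non-negative integers such that every $n$ is a sum of two elements of $A$, in at most $O(\log n/\log\log n)$ ways. This improves the order of magnitude in Erdős's 1954 bound $O(\log n)$. It also disproves the strong form of the Erdős–Turán conjecture, posed by Erdős in 1956, which asserts that $\limsup r_A(n)/\log n>0$ for every basis of order two. The basis is a union of independent random algebraic multisets.

## 1. Introduction

Let $\mathbb N=\{0,1,2,\dots\}$. For $A\subseteq\mathbb N$, put
$$r_A(n)=\#\{(a,b)\in A^2:a+b=n\}.$$
Call $A$ a *basis* if $r_A(n)\ge1$ for all large $n$. Erdős and Turán [9] conjectured in 1941 that $r_A$ is unbounded for every basis. In 1954, Erdős [7] used the probabilistic method to construct a basis with $r_A(n)=O(\log n)$. He then asked whether this is best possible [8, p. 132].

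**Strong Erdős–Turán conjecture.** *Every basis $A$ satisfies $\limsup_{n\to\infty}r_A(n)/\log n>0$.*

Táfula [12] recently gave probabilistic evidence for this, and conjectured that the upper limit is always at least $1$.

### Previous results

To my knowledge, the order of magnitude in Erdős's bound has not been improved. The closest results are these.

- Dubickas [6] obtained the explicit bound $r_A(n)<(2e+\varepsilon)\log n$ for large $n$.
- Ruzsa [11] constructed a basis with $\sum_{n\le x}r_A(n)^2=O(x)$. Chen [4] constructed one with $r_A(n)=2$ on a set of density one. These statements give no sublogarithmic bound at the exceptional integers.
- Ruzsa's work gives bases of all finite cyclic groups with uniformly bounded representation functions. Ding, Sun and Zhao [5] reduced the bound to $128$.
- Jain, Pham, Sawhney and Zakharov [10] used Ruzsa's sets as digits to give an explicit basis of $\mathbb N$ with $r_A(n)\le n^{O(1/\log\log n)}$.

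In the other direction, Borwein, Choi and Chu [1] proved that $A+A=\mathbb N$ forces $\sup_n r_A(n)\ge8$.

### New results

**Theorem 1.** *There is a set $A\subseteq\mathbb N$ with $A+A=\mathbb N$ and*
$$r_A(n)=O\!\left(\frac{\log n}{\log\log n}\right).$$
*Moreover, $|A\cap[0,x]|=O(\sqrt x)$, and $\sum_{n\le x}\exp(\theta r_A(n))=O_\theta(x)$ for every $\theta>0$.*

Thus the strong Erdős–Turán conjecture is false, as is Táfula's conjecture. The last assertion extends Ruzsa's mean-square theorem to all moments at once. The original conjecture, that $r_A$ is unbounded, is not decided here.

Theorem 1 follows from a more general result, which allows a prescribed minimum number of representations.

**Theorem 2.** *Let $F:[1,\infty)\to[1,\infty)$ be non-decreasing, with $F(2x)=O(F(x))$ and $F(x)\le\log x$ for large $x$. There are a set $A\subseteq\mathbb N$ with $A+A=\mathbb N$ and constants $C,c>0$ such that, for all $x,y\ge1$,*
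$$\#\{n\le x:r_A(n)\ge y\}\le Cx\left(\frac{CF(x)}{y}\right)^{cy}.\tag{1}$$
*Furthermore, $|A\cap[0,x]|=O(\sqrt{xF(x)})$, and for all large $n$,*
$$F(n)\le r_A(n)=O\!\left(\frac{\log n}{\log\big(2\log n/F(n)\big)}\right).\tag{2}$$

In particular, if $F(n)=o(\log n)$, then $F(n)\le r_A(n)=o(\log n)$.

### Method

Our use of several copies to obtain the lower bound in Theorem 2 follows the multi-hypergraph construction of Xu, Zhang and Ge [13], which builds on Bukh's random algebraic method [2] and on work of Bukh and Tait [3]. They superpose independent random algebraic objects and keep multiplicities. They then count configurations according to the objects that contribute to them, using both bounded degree and independence.

We superpose independently shifted parabolas, with different primes at different scales. There are two kinds of sums.

- **Sums within one scale** are controlled algebraically, using Ruzsa's three parabolas [11] in two digits, as in the digit construction of [10]. For every choice of shifts, these sums cover the required interval with controlled multiplicity. Covering is the step that forces a logarithmic mean in Erdős's construction.
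- **Sums from different scales** involve different characteristics, so degree bounds do not apply. We shift the second digit independently over each value of the first. The number of these representations then has a Poisson-type upper tail.

For Theorem 1 the mean is bounded, and such a tail drops below $1/n$ at height $O(\log n/\log\log n)$.

**Notation.** We write $\mathbf e(z)=\exp(2\pi iz)$, and $\|z\|$ for the distance from $z$ to the nearest integer. For a $Q$-periodic function $\phi$ on $\mathbb Z$, let $\widehat\phi(\alpha)=\sum_{s\bmod Q}\phi(s)\mathbf e(-\alpha s/Q)$. The symbol $*$ denotes convolution on $\mathbb Z$. In Sections 2–4, all constants implied by $\ll$ are absolute.

## 2. Preliminaries

We use the following standard form of Chernoff's inequality.

**Lemma 3.** *Let $X$ be a finite sum of independent random variables with values in $[0,B]$, and suppose that $\mathbb EX\le\mu$, where $\mu>0$. For every $y>0$,*
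$$\mathbb P(X\ge y)\le(e\mu/y)^{y/B}.$$

*Proof.* We may assume $z=y/\mu>1$. By convexity, each summand $X_i$ satisfies
$$\mathbb Ez^{X_i/B}\le1+(z-1)\mathbb EX_i/B\le\exp(z\,\mathbb EX_i/B).$$
Hence $\mathbb Ez^{X/B}\le e^{y/B}$, and Markov's inequality finishes the proof. ∎

Call a prime $p$ *admissible* if $p>12$ and $p\equiv3\pmod 8$. Then $2$ is a quadratic non-residue modulo $p$. For admissible $p$ and $s\in\mathbb Z$, let $\rho_p(s)$ be the number of triples
$$(x,\lambda,\delta)\in\{0,\dots,p-1\}\times\{3,4,6\}\times\{0,1\}$$
such that
$$s\equiv x+p(\lambda x^2-\delta)\pmod{p^2}.$$
The function $\rho_p$ has period $p^2$. Counting all triples, and then those with $x\equiv s\pmod p$, gives
$$\sum_{s\bmod p^2}\rho_p(s)=6p,\qquad\sum_{i=0}^{p-1}\rho_p(s-ip)=6.\tag{3}$$
In particular, $\rho_p\le6$. The next lemma is essentially Ruzsa's [11].

**Lemma 4.** *For admissible $p$ and every integer $n$,*
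$$1\le\sum_{s\bmod p^2}\rho_p(s)\rho_p(n-s)\le144.$$

*Proof.* Write $n=u+pv$ with $0\le u<p$. The sum counts pairs of triples $(x,\lambda,\delta)$, $(x',\lambda',\delta')$ for which there is $\kappa\in\{0,1\}$ with
$$x+x'=u+\kappa p,\qquad\lambda x^2+\lambda'x'^2\equiv v+\delta+\delta'-\kappa\pmod p.$$
There are $72$ choices of $(\lambda,\lambda',\delta,\delta',\kappa)$. For each, substituting $x'\equiv u-x$ gives a quadratic congruence in $x$ with leading coefficient $\lambda+\lambda'\not\equiv0\pmod p$. This proves the upper bound.

For the lower bound, consider the congruence $\lambda x^2+\lambda'(u-x)^2\equiv v\pmod p$. Its discriminant is $4((\lambda+\lambda')v-\lambda\lambda'u^2)$. This equals $32(v-2u^2)$ for $(\lambda,\lambda')=(4,4)$, and $36(v-2u^2)$ for $(\lambda,\lambda')=(3,6)$.

Since $2$ is a non-residue, one of these two numbers is a square modulo $p$, possibly zero. Take a corresponding solution $x$, and take $x'\equiv u-x$, with $0\le x,x'<p$. Define $\kappa$ by $x+x'=u+\kappa p$, and set $\delta=\kappa$ and $\delta'=0$. ∎

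We also need two equidistribution estimates.

**Lemma 5.** *Let $p\ne p'$ be admissible primes.*

*(a) If $P$ is a finite arithmetic progression with difference coprime to $p$, then*
$$\sum_{b\in P}\rho_p(b)\ll\frac{|P|}{p}+\sqrt p\,\log^2p.$$

*(b) For every finite interval $I$ of integers and all $m,n\in\mathbb Z$,*
$$\sum_{b\in I}\rho_{p'}(b-m)\rho_p(n-b)\ll\frac{|I|}{pp'}+\sqrt{pp'}\,\log^2(pp').$$

*Proof.* Put $\psi_p=\rho_p-6/p$. By (3), $\widehat\psi_p(0)=0$. For $\alpha\not\equiv0\pmod{p^2}$, the coefficient $\widehat\psi_p(\alpha)$ is a sum of six terms, each a unimodular multiple of a sum
$$S=\sum_{x=0}^{p-1}\mathbf e\!\left(-\frac{\alpha x}{p^2}-\frac{\alpha\lambda x^2}{p}\right),\qquad\lambda\in\{3,4,6\}.$$
If $p\mid\alpha$, then $S=0$. Otherwise, expanding $|S|^2$ and summing geometric series gives
$$|S|^2\le p+2\sum_{d=1}^{p-1}\left|\sum_{x=0}^{p-1-d}\mathbf e\!\left(\frac{2\alpha\lambda dx}{p}\right)\right|\le p+\sum_{d=1}^{p-1}\left\|\frac{2\alpha\lambda d}{p}\right\|^{-1}\ll p\log p.$$
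Thus
$$\max_\alpha|\widehat\psi_p(\alpha)|\ll\sqrt{p\log p}.\tag{4}$$

Now let $\phi$ be $Q$-periodic, with $\widehat\phi(0)=0$ and $|\widehat\phi|\le\Delta$. If $P$ is a progression whose difference $d$ is coprime to $Q$, Fourier inversion gives
$$\left|\sum_{b\in P}\phi(b)\right|\le\frac\Delta Q\sum_{\gamma=1}^{Q-1}\frac1{2\|\gamma d/Q\|}\ll\Delta\log Q.\tag{5}$$
Taking $\phi=\psi_p$ proves (a).

For (b), expand the summand as
$$\frac{36}{pp'}+\frac6p\psi_{p'}(b-m)+\frac6{p'}\psi_p(n-b)+\psi_{p'}(b-m)\psi_p(n-b).$$
The two middle terms are handled by (4) and (5). The last term has period $(pp')^2$. By the Chinese remainder theorem it has mean zero, and each of its Fourier coefficients has modulus $|\widehat\psi_{p'}(\beta)|\,|\widehat\psi_p(\alpha)|$ for some $\alpha,\beta$. So (5) applies to it with $\Delta\ll\sqrt{pp'}\log(pp')$. ∎

## 3. The random multiset

### Scales

Put $t_k=2^k$. By the prime number theorem for arithmetic progressions, for all large $k$ we can fix admissible primes
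$$p_k\in[t_k^3,2t_k^3],\qquad q_k\in[t_k^2,2t_k^2].$$
The primes $p_k$ are distinct. Set
$$M_k=p_k^2q_k^2,\qquad K=2^{16},\qquad I_k=[M_k,KM_k)\cap\mathbb Z.$$
Then
$$t_k^{10}\le M_k\le16t_k^{10},\qquad 2^6\le M_{k+1}/M_k\le2^{14}.\tag{6}$$
In particular, every integer lies in at most three of the intervals $[M_k,2KM_k)$.

Let $k_0$ be any integer exceeding a sufficiently large absolute constant. Let $(h_k)_{k\ge k_0}$ be a non-decreasing sequence of integers with $1\le h_k\le k$. This is the number of copies used at scale $k$; a constant sequence suffices for Theorem 1. All scale indices below are at least $k_0$.

### Strands

Fix $k$, and write $p=p_k$ and $q=q_k$. Let $\Omega_k$ be the set of labels $\omega=(k,i,x,\lambda,\delta)$ with
$$0\le i<h_k,\qquad0\le x<p,\qquad\lambda\in\{3,4,6\},\qquad\delta\in\{0,1\}.$$
Let $s_\omega\in[0,p^2)$ be the residue of $ip+x+p(\lambda x^2-\delta)$ modulo $p^2$. By (3), the number of $\omega\in\Omega_k$ with $s_\omega\equiv a\pmod{p^2}$ is
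$$\sigma_k(a):=\sum_{i=0}^{h_k-1}\rho_p(a-ip)\le6.$$

For each label choose a shift $\xi_\omega\in\mathbb Z/q^2\mathbb Z$ uniformly at random, independently over all labels and all scales. Define the *strand* $f_\omega:\mathbb Z\to\{0,\dots,6\}$ by
$$f_\omega(a)=\begin{cases}\rho_q\!\left(\dfrac{a-s_\omega}{p^2}-\xi_\omega\right)&\text{if }a\in I_k\text{ and }a\equiv s_\omega\pmod{p^2},\\[2mm]0&\text{otherwise.}\end{cases}$$
Our multiset has multiplicity function $f$, where
$$f_k=\sum_{\omega\in\Omega_k}f_\omega,\qquad f=\sum_{k\ge k_0}f_k.$$

There are $6ph_k$ strands at scale $k$, each of total mass $6q(K-1)$. Hence, for every choice of shifts,
$$f_k\le36,\qquad f\le108,\qquad\sum_af_k(a)\le36Kh_k\sqrt{M_k}.\tag{7}$$
Also, by (3),
$$\mathbb Ef_k(a)=\frac6{q_k}\,\sigma_k(a)\,\mathbf 1_{I_k}(a).\tag{8}$$

### Sums within one scale

**Lemma 6.** *For every choice of shifts, $(f_k*f_k)(n)\le144^2Kh_k^2$ for all $n$, and*
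$$(f_k*f_k)(n)\ge h_k^2\qquad\text{whenever }3M_k\le n<3M_{k+1}.$$

*Proof.* A pair $(\omega,\omega')\in\Omega_k^2$ can contribute only if $s_\omega+s_{\omega'}\equiv n\pmod{p^2}$. Applying Lemma 4 to each pair of copy indices $(i,i')$ shows that there are between $h_k^2$ and $144h_k^2$ such pairs.

Fix one, and put $m=(n-s_\omega-s_{\omega'})/p^2$. If $a=s_\omega+p^2z$ and both $a$ and $n-a$ lie in $I_k$, then
$$f_\omega(a)f_{\omega'}(n-a)=\rho_q(z-\xi_\omega)\,\rho_q(m-z-\xi_{\omega'}).$$
As $a$ runs through its residue class in an interval of length $M_k$, the integer $z$ runs through all residues modulo $q^2$ once. By Lemma 4, the right side then sums to a number between $1$ and $144$.

The interval $I_k$ consists of $K-1$ intervals of length $M_k$, which gives the upper bound. For the lower bound, use only $a\in[M_k,2M_k)$. For these $a$, (6) gives $M_k<n-a<3M_{k+1}<KM_k$, so $n-a\in I_k$. ∎

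## 4. Sums from different scales

Put
$$g_k=\sum_{j<k}f_j,\qquad Y_k=f_k*g_k.$$
The function $Y_k$ is supported in $[M_k,2KM_k)$. We first show that the earlier scales are well distributed modulo $p_k^2$.

**Lemma 7.** *There is an absolute constant $C_1$ such that, for each $k\ge k_0$, with probability at least $1-8^{-k}$ both of the following hold for all integers $n$:*
$$\sum_{b\equiv n\ (\mathrm{mod}\ p_k^2)}g_k(b)\le408,\tag{9}$$
$$\sum_bg_k(b)\rho_{p_k}(n-b)\le C_1h_kt_k^2.\tag{10}$$

*Proof.* Write $t=t_k$. Both sums depend only on $n$ modulo $p_k^2$, so there are at most $4t^6$ values of $n$ to consider. Fix one.

**Proof of (9).** If $j<k/2$, then $I_j\subseteq[0,16Kt^5)\subseteq[0,p_k^2)$. The last interval contains just one integer congruent to $n$. By (7), these scales together contribute at most $108$.

Let $X$ be the contribution of the scales $k/2\le j<k$. It is a sum of independent contributions, one from each strand.

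A strand at scale $j$ is supported in one residue class modulo $p_j^2$. The further condition $b\equiv n\pmod{p_k^2}$ determines $b$ modulo $p_j^2p_k^2$. Since $Kq_j^2\le4Kt^4\le t^6\le p_k^2$, the interval $I_j$ contains at most one such $b$. Thus each strand contributes at most $6$.

The integers of $I_j$ congruent to $n$ modulo $p_k^2$ form a progression whose difference is coprime to $p_j$. Its length is at most $KM_j/p_k^2+1\ll t_j^4$. Use (8), and apply Lemma 5(a) to each of the $h_j$ translates in $\sigma_j$. This gives
$$\mathbb EX\ll\sum_{k/2\le j<k}\frac{h_j}{t_j^2}\left(t_j+t_j^{3/2}k^2\right)\ll k^3t^{-1/4}.$$
As $k_0$ is large, $\mathbb EX\le t^{-1/5}$. By Lemma 3,
$$\mathbb P(X\ge300)\le(et^{-1/5}/300)^{50}\le t^{-10}.$$

**Proof of (10).** Let $Z$ be the sum in (10). It too is a sum of independent contributions, one from each strand at a scale $j<k$.

Such a strand is bounded by $6$. It is supported on a progression $P$ of difference $p_j^2$ and length at most $Kq_j^2\ll t^4$. Apply Lemma 5(a) to the prime $p_k$ and the progression $n-P$. The contribution of the strand is $O(t+t^{3/2}k^2)$, and hence at most $t^{7/4}$.

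By (8) and Lemma 5(b),
$$\begin{aligned}\mathbb EZ&\ll\sum_{j<k}\frac{h_j}{q_j}\left(\frac{M_j}{p_jp_k}+\sqrt{p_jp_k}\,k^2\right)\\&\ll h_k\sum_{j<k}\left(t_j^5t^{-3}+t_j^{-1/2}t^{3/2}k^2\right)\ll h_kt^2.\end{aligned}$$
Choose an absolute constant $C_0\ge1$ with $\mathbb EZ\le C_0h_kt^2$, and set $C_1=e^2C_0$. Lemma 3, with $B=t^{7/4}$, gives
$$\mathbb P(Z\ge C_1h_kt^2)\le\exp(-t^{1/4}).$$

Summing over $n$, the total failure probability is at most
$$4t^6\left(t^{-10}+\exp(-t^{1/4})\right)\le t^{-3}=8^{-k}.\qquad∎$$

We can now choose the shifts at all scales.

**Proposition 8.** *There are absolute constants $B,C_2$ and a choice of all the shifts such that, for every $k\ge k_0$ and every integer $y\ge1$,*
$$\#\{n:Y_k(n)\ge y\}\le2KM_k\left(\frac{C_2h_k^2}{y}\right)^{y/B}.\tag{11}$$

*Proof.* Set $B=6\cdot408$ and $C_2=4^B\cdot6eC_1$. Let $G_k$ be the event in Lemma 7; it depends only on the shifts at scales below $k$. Let $E_k$ be the event that (11) holds for this $k$ and all $y\ge1$; it depends only on the shifts at scales up to $k$.

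Condition on any choice of the shifts below scale $k$ for which $G_k$ holds. For each $n$,
$$Y_k(n)=\sum_{\omega\in\Omega_k}\ \sum_bf_\omega(n-b)g_k(b)$$
is then a sum of independent random variables indexed by $\omega$. The inner sum involves only $b\equiv n-s_\omega\pmod{p_k^2}$, so it is at most $B$ by (9). By (8) and (10), the conditional mean of $Y_k(n)$ is at most
$$\frac6{q_k}\sum_{i=0}^{h_k-1}\sum_bg_k(b)\rho_{p_k}(n-ip_k-b)\le6C_1h_k^2.$$

By Lemma 3, the conditional expectation of the left side of (11) is at most
$$2KM_k\left(\frac{6eC_1h_k^2}{y}\right)^{y/B}.$$
This is $4^{-y}$ times the right side of (11). By Markov's inequality, $E_k$ fails with conditional probability at most $\sum_{y\ge1}4^{-y}<1/2$.

Let $\pi_k=\mathbb P(E_{k_0}\cap\dots\cap E_k)$, with $\pi_{k_0-1}=1$. The preceding bound and Lemma 7 give
$$\pi_k\ge\tfrac12\,\mathbb P(E_{k_0}\cap\dots\cap E_{k-1}\cap G_k)\ge\tfrac12\left(\pi_{k-1}-8^{-k}\right).$$
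By induction, $\pi_k\ge4^{-k}>0$ for all $k\ge k_0$.

Thus, for every $k$, some choice of the shifts up to scale $k$ satisfies $E_{k_0},\dots,E_k$. These partial choices, ordered by extension, form an infinite finitely branching tree. By König's lemma it has an infinite branch, and this branch satisfies every $E_k$. ∎

## 5. Proofs of the theorems

*Proof of Theorem 2.* Constants in this proof may depend on $F$. Put
$$h_k=\left\lceil108\sqrt{F(3M_{k+1})}\right\rceil.$$
This sequence is non-decreasing and is $O(\sqrt k)$. We may therefore choose $k_0$ large enough that $h_k\le k$ for all $k\ge k_0$. By (6) and the doubling condition on $F$,
$$h_k^2\ll F(M_k).\tag{12}$$
Fix shifts as in Proposition 8, and define
$$A=\{a:f(a)>0\}\cup\{0,1,\dots,3M_{k_0}-1\}.$$

**Covering and size.** If $n<3M_{k_0}$, then $n=n+0\in A+A$. Otherwise, $3M_k\le n<3M_{k+1}$ for some $k\ge k_0$. Then (7) and Lemma 6 give
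$$r_A(n)\ge\frac{(f*f)(n)}{108^2}\ge\frac{h_k^2}{108^2}\ge F(n)\ge1.$$
Hence $A+A=\mathbb N$, and the lower bound in (2) holds. By (6), (7) and (12),
$$|A\cap[0,x]|\le3M_{k_0}+\sum_{k:\,M_k\le x}36Kh_k\sqrt{M_k}\ll\sqrt{xF(x)}.$$

**The tail bound.** At most $6M_{k_0}$ ordered representations of $n$ use an element below $3M_{k_0}$. Therefore
$$r_A(n)\le6M_{k_0}+(f*f)(n)=6M_{k_0}+\sum_k\big((f_k*f_k)(n)+2Y_k(n)\big).$$
The $k$th term vanishes unless $M_k\le n<2KM_k$, which holds for at most three values of $k$. By Lemma 6 and (12), there is a constant $C_3$ such that, for all $n\le x$,
$$r_A(n)\le C_3F(x)+6\max_{k:\,M_k\le x}Y_k(n).\tag{13}$$
An empty maximum is taken to be zero.

Choose $C\ge\max(2C_3,4K)$ so large that $12C_2h_k^2\le CF(M_k)$ for all $k$. Put $c=1/(12B)$.

If $y<CF(x)$, then (1) is trivial, so suppose that $y\ge CF(x)$. By (13), every $n\le x$ with $r_A(n)\ge y$ satisfies $Y_k(n)\ge\lceil y/12\rceil$ for some $k$ with $M_k\le x$. Since $CF(x)/y\le1$, Proposition 8 bounds the number of such $n$ by
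$$\sum_{k:\,M_k\le x}2KM_k\left(\frac{CF(x)}y\right)^{y/(12B)}\le4Kx\left(\frac{CF(x)}y\right)^{cy}.$$
This proves (1).

**The pointwise bound.** Let $n$ be large, and apply (1) with $x=n$ and $y=r_A(n)$. The left side is at least $1$, so
$$cy\log\frac{y}{CF(n)}\le\log(Cn)\le2\log n.\tag{14}$$
Put $w=2\log n/F(n)\ge2$. If $y\le2C\log n/\log w$, the upper bound in (2) holds. Otherwise,
$$\frac y{CF(n)}>\frac w{\log w}\ge\sqrt w,$$
and (14) gives $y\le4\log n/(c\log w)$. This proves (2). ∎

*Proof of Theorem 1.* Apply Theorem 2 with $F\equiv1$. This gives $A+A=\mathbb N$, the bound on $|A\cap[0,x]|$, and $r_A(n)=O(\log n/\log\log n)$. Finally, for each $\theta>0$, (1) gives
$$\sum_{n\le x}e^{\theta r_A(n)}\le Cx\sum_{y=1}^\infty e^{\theta y}(C/y)^{cy}=O_\theta(x).\qquad∎$$
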